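# Degenerating Potentials and Discrete Energy Spectra

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Dorfmeister, Pedit and Wu [DPW] obtain the harmonic maps of a disc into a symmetric space from matrix valued meromorphic one forms $\lambda^{-1}\omega$, called potentials. Their method has three parts:

1. Integrate $dP=P\lambda^{-1}\omega$ to a frame $P$ with values in a loop group.
2. Factor $P=Fb$, where $F$ is real for $|\lambda|=1$ and $b$ is holomorphic for $|\lambda|<1$.
3. Read off the harmonic map, or a surface of constant mean curvature (CMC), from $F$.

Dorfmeister and Haak [DH] determined which singular potentials still give smooth CMC surfaces. They treat a singularity in two stages. First, a residue decides whether the frame contains a logarithm. What is left is then removed by dressing, that is, by multiplying the frame from the left by a loop which does not depend on the point of the surface. Dressing does not affect smoothness.

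A residue and a dressing also appear below, at a singular member of a family rather than a singular point of one surface. We study the following question. Can the energies $E(\phi)=\frac12\int|d\phi|^2$ of the harmonic maps from a closed surface into a closed real analytic manifold $N$ have a finite accumulation point? By the work of Simon [Si], this cannot happen along a smoothly convergent sequence. Sequences of bounded energy may, however, split off bubbles. Lin [Li] conjectured that the energies are nevertheless discrete when the domain is $S^2$. For other closed domains see [Fe], [R1].

Discreteness is known for harmonic spheres in compact groups and symmetric spaces [Va], [BR], and for analytic targets of nonpositive curvature, which admit no bubbles [AS]. Rupflin [R1], [R2] excluded accumulation at certain low levels, where the bubble tree is simple. The corresponding gap for the CMC equation is proved in [MRS].

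The question also arises for the areas of minimal and CMC surfaces of a given genus. There the conformal structure can degenerate as well. For embedded minimal surfaces in $S^3$ this is prevented by the compactness theorem of Choi and Schoen [CS], which does not cover immersions.

Let $N$ be any closed locally symmetric Riemannian manifold, and fix $g\ge0$ and $\Lambda>0$. We will prove that each of the following sets is finite:

- **(A)** the set of areas $\le\Lambda$ of closed branched minimal surfaces of genus $g$ in $N$;
- **(B)** the set of energies $\le\Lambda$ of harmonic maps from a fixed closed Riemann surface into $N$;
- **(C)** the set of areas $\le\Lambda$ of closed branched surfaces of genus $g$ and mean curvature $1$ in $\mathbb R^3$.

In each case the maps even fall into finitely many deformation classes. Nothing is assumed about bubbles, Jacobi fields or embeddedness. For genus at least two we know of no earlier proof of (C), of (A) for $N=S^3$, or of (B) for $N=S^2$. The method needs local symmetry, and we do not settle the conjecture for general analytic targets.

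Section 2 describes harmonic maps on the neck $xy=t$ by potentials. Their dependence on $t$ fails to be analytic only through one dressing transformation, which is controlled by $t\log|t|$ and by $\log|t|$ times a residue. In section 3 we deduce that a degenerating sequence lies in a set given by finitely many analytic and logarithmic equations in finitely many variables. Such a set has finitely many components. Section 4 derives (A), (B) and (C). Some standard formulas are collected in an appendix.

Traizet [Tr] opened nodes in the DPW method, and treated $t\log t$ as a separate variable, in order to construct CMC surfaces. Here we need a description of all maps near an arbitrary limit. The passage from convergent logarithmic expansions to finiteness has a precedent in the work of Moussu and Roche on limit cycles [MR].

Throughout, "analytic" means real analytic. Closed surfaces are oriented and, unless stated otherwise, connected.

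## 2 The frame equation on $xy=t$

**2.1** Let $\mathcal W$ be the Banach algebra of loops $G=\sum_lG_l\lambda^l$, $|\lambda|=1$, of complex $n\times n$ matrices, with norm $\sum(1+|l|)|G_l|$. We use three closed subalgebras:

- $\mathcal W_-$ consists of the loops with only negative powers of $\lambda$;
- $\mathcal W_+$ consists of the loops without negative powers;
- $\mathcal W_{\mathbb R}$ consists of the loops of real matrices which vanish at $\lambda=1$.

Let $\pi_-$ be the projection onto $\mathcal W_-$ along $\mathcal W_+$. It restricts to a real linear isomorphism $\mathcal W_{\mathbb R}\to\mathcal W_-$, with inverse
$$G\mapsto G+\bar G-(G+\bar G)(1).\tag{2.1.1}$$
By the inverse function theorem, every $G$ near $I$ has unique factorizations
$$G=G_-G_+=Fb,\qquad G_-\in I+\mathcal W_-,\quad F\in I+\mathcal W_{\mathbb R},\quad G_+,b\in\mathcal W_+,$$
with all factors near $I$. The factors depend analytically on $G$. We write $\mathrm{Iw}(G)=F$ and $\Psi(G)=F(-1)$. For a constant matrix $\zeta$, (2.1.1) gives
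$$d\Psi_I(\lambda^{-1}\zeta)=-4\,\mathrm{Re}\,\zeta.\tag{2.1.2}$$

A map $\Phi$ from a Riemann surface to $GL(n,\mathbb R)$ is called harmonic if $A=\frac12\Phi^{-1}d\Phi$ is coclosed. Let $A'$ and $A''$ be the $(1,0)$ and $(0,1)$ parts of $A$. Then $\Phi$ is harmonic if and only if the $\mathcal W_{\mathbb R}$-valued form
$$\alpha=(1-\lambda^{-1})A'+(1-\lambda)A''\tag{2.1.3}$$
is flat (see A.1).

**2.2** For small $t\in\mathbb C$ put
$$Z_t(R)=\{(x,y):xy=t,\ |x|\le R,\ |y|\le R\},\qquad Z_t=Z_t(1).$$
For $t\ne0$ we write $x=e^z$, $z=\sigma+i\theta$, and use the metric $|dz|^2$. We call $\{\frac12\le|x|\le1\}$ and $\{\frac12\le|y|\le1\}$ the collars of $Z_t$, and $\{|x|=|y|\}$ its middle circle.

For a complex Banach space $\mathcal V$ and $e=0,1$, let $\mathcal O_e(\mathcal V)$ be the space of series
$$f=f_0+\sum_{m>0}(f_mx^m+f_{-m}y^m),\qquad \|f\|=\sum_{m\in\mathbb Z}(1+|m|)^e|f_m|<\infty.$$
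This space does not depend on $t$. If $\mathcal V$ is a Banach algebra, we multiply by the rule $xy=t$. The product is then a power series in $t$ whose coefficients are bilinear maps of norm at most one. Hence multiplication, and inversion near $I$, are analytic jointly in their arguments and in $t$, including at $t=0$.

The derivative $\partial_z$ is the bounded operator $D:\mathcal O_1\to\mathcal O_0$, $(Df)_m=mf_m$.

**2.3** Our potentials are $\lambda^{-1}\eta\,dx/x$ with $\eta\in\mathcal O_0(\mathbb C^{n\times n})$. We call $\xi=\eta_0$ the residue. In general the frame has monodromy, so we look for it in the form $G=e^{-izX}P$, with $X\in\mathcal W_{\mathbb R}$ and $P\in I+\mathcal O_1(\mathcal W_-)$. We require $\pi_-(G^{-1}dG)=\lambda^{-1}\eta\,dz$ and normalize at $x=1$. This gives
$$P^{-1}DP-\pi_-(iP^{-1}XP)=\lambda^{-1}\eta,\qquad P(1,t)=I.\tag{2.3.1}$$

**Theorem:** *For small $(\eta,t)$, equation (2.3.1) has a unique solution $(P,X)$ near $(I,0)$, and it depends analytically on $(\eta,t)$. There is an analytic family of real linear maps $\mathcal X(\eta,t):\mathbb C^{n\times n}\times\mathbb C\to\mathcal W_{\mathbb R}$ such that*
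$$X(\eta,t)=\mathcal X(\eta,t)(\xi,t).\tag{2.3.2}$$

<u>Proof:</u> The two equations define an analytic map with values in $\mathcal O_0(\mathcal W_-)\times\mathcal W_-$. At $P=I$, $X=0$, $\eta=0$, $t=0$ its derivative with respect to $(P,X)$ is
$$(\dot P,\dot X)\mapsto\big(D\dot P-i\pi_-\dot X,\ \dot P(1,0)\big).$$
This is an isomorphism. The nonconstant terms of the first entry determine $\dot P_m$ for $m\neq0$, its constant term determines $\dot X$, and the second entry then determines $\dot P_0$. The implicit function theorem gives the first claim.

For $t=0$ the map $f\mapsto f_0$ is an algebra homomorphism. Applied to (2.3.1), it yields
$$-\pi_-(iP_0^{-1}XP_0)=\lambda^{-1}\xi.$$
Since $P_0$ is near $I$, the left side is an injective linear function of $X\in\mathcal W_{\mathbb R}$. So $X$ vanishes when $t=0$ and $\xi=0$. With $\eta=\xi+\eta^\circ$ we get
$$X(\eta,t)=\int_0^1\frac{d}{dr}X(r\xi+\eta^\circ,rt)\,dr,$$
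which has the form (2.3.2). $\square$

**Remark:** For $t=0$ the proof shows that a logarithm occurs exactly if the residue is nonzero. This takes the place of the residue condition in [DH, section 2]. For $X=0$, (2.3.1) is the equation of step 1 in the introduction.

**2.4** We want to define a harmonic map by
$$\Phi=\Phi_0\,\Psi\big(|x|^{-iX}P\big),\tag{2.4.1}$$
where $\Phi_0$ is a constant real matrix. On the $x$-collar this is analytic in $(\eta,t)$. On the $y$-collar we have $|x|^{-iX}=|t|^{-iX}|y|^{iX}$. So the only obstacle to analyticity at $t=0$ is the dressing by the constant loop $|t|^{-iX}$.

Dressing by any loop near $I$ gives a smooth result. We may therefore give this loop parameters of its own. Let
$$p=(\Phi_0,\eta,t,\hat\xi,\hat t),\qquad \hat\xi\in\mathbb C^{n\times n},\quad\hat t\in\mathbb C.$$
These tuples form a real Banach space $\mathcal P$. For $p$ near $p_*=(I,0,0,0,0)$ put
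$$Y=\mathcal X(\eta,t)(\hat\xi,\hat t),$$
and define on the two collars
$$\Phi_p^+(x)=\Phi_0\Psi\big(|x|^{-iX}P(x,t/x)\big),\qquad \Phi_p^-(y)=\Phi_0\Psi\big(e^{-iY}|y|^{iX}P(t/y,y)\big).$$
We call $p$ *admissible* if
$$X|_{\lambda=-1}=0,\qquad t\ne0,\qquad \hat\xi=\xi\log|t|,\qquad \hat t=t\log|t|.\tag{2.4.2}$$
In this case $Y=X\log|t|$, by (2.3.2).

**Proposition:** *Let $V$ be a neighbourhood of $I$ in $GL(n,\mathbb R)$. For $p$ near $p_*$ the maps $\Phi_p^\pm$ take values in $V$. If $p$ is also admissible, then (2.4.1) defines a map $\Phi_p:Z_t\to V$ which equals $\Phi_p^\pm$ on the collars and is analytic and harmonic in the interior.*

<u>Proof:</u> For admissible $p$ we have $\|X\log|x|\,\|\le\|Y\|$ on all of $Z_t$. Hence every argument of $\Psi$ above tends uniformly to $I$ as $p\to p_*$. Only harmonicity remains to be shown.

On the universal cover put
$$G=e^{-izX}P,\qquad F=e^{\theta X}\,\mathrm{Iw}\big(|x|^{-iX}P\big).\tag{2.4.3}$$
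Then $G=Fb$ with $b$ invertible in $\mathcal W_+$, so that
$$F^{-1}dF=b\,(G^{-1}dG)\,b^{-1}-db\,b^{-1}.$$
This form takes values in $\mathcal W_{\mathbb R}$. By (2.3.1) its negative part is $-\lambda^{-1}A'$, where $A'=-b(0)\eta\,b(0)^{-1}dz$ and $b(0)$ is the value at $\lambda=0$. By (2.1.1), $F^{-1}dF$ has the shape (2.1.3). It is flat, so $F(-1)$ is harmonic. Finally, $X|_{\lambda=-1}=0$ gives $\Phi_p=\Phi_0F(-1)$. $\square$

**2.5** Let $\mathcal A$ be the space of real matrix functions on the circle whose Fourier coefficients satisfy $\sum(1+|m|)|f_m|<\infty$. We denote by $\mathcal R(p)$ the pair of restrictions of $\Phi_p^+$ and $\Phi_p^-$ to the unit circle.

**Proposition:** *On a neighbourhood of $p_*$ the following holds.*

*a) The values of $\Phi_p^\pm$ at any point of the collars, their restrictions to the circle of radius $\frac12$ in the $C^3$ norm, and $\mathcal R(p)\in\mathcal A^2$ depend analytically on $p$.*

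*b) The derivative $\partial_\eta\mathcal R(p)$ is a Fredholm operator.*

<u>Proof:</u> a) Restriction of elements of $\mathcal O_1(\mathcal W)$ to one of the circles, or to a point of a collar, is a convergent power series in $t$ of bounded operators into the corresponding space of $\mathcal W$-valued functions. Thus the arguments of $\Psi$ are analytic in $p$. They equal $I$ at $p_*$.

A continuous real $m$-linear map on $\mathcal W$ acts pointwise on each of these function spaces, and its norm grows at most by a factor $C^m$. So the power series of $\Psi$ at $I$ converges on a small ball in each of them.

b) The Fredholm property is open, so we may take $p=p_*$. A variation $\dot\eta$ gives $\dot Y=0$ and $\dot P=\lambda^{-1}\zeta$ with $D\zeta=\dot\eta-\dot\eta_0$. By (2.1.2), and up to constant functions, its image is
$$\Big(-4\,\mathrm{Re}\sum_{m>0}\frac{\dot\eta_m}{m}x^m,\quad 4\,\mathrm{Re}\sum_{m>0}\frac{\dot\eta_{-m}}{m}y^m\Big).$$
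This maps $\{\dot\eta_0=0\}$ isomorphically onto the pairs of functions in $\mathcal A$ with mean zero. Both subspaces have finite codimension. $\square$

**2.6** Next we show that the construction gives all harmonic maps which move little along the neck. Let $L=-\log|t|\ge1$, and let $\Phi$ be harmonic on $Z_t(2)$. Denote by $a(\sigma)$ the maximum of $|A|$ on the circle $|x|=e^\sigma$.

**Theorem:** *There are $\epsilon_0,C>0$, depending only on $n$, with the following property. Assume that*
$$|t|L,\qquad|\Phi(1,t)-I|,\qquad\max a,\qquad\int a\,d\sigma,\qquad L\,a(-L/2)\tag{2.6.1}$$
*are all at most $\epsilon\le\epsilon_0$. Then $\Phi=\Phi_p$ on $Z_t$ for an admissible $p$ with*
$$\|p-p_*\|\le C\epsilon,\qquad|\eta_m|\le C\epsilon\,2^{-|m|}.$$

<u>Proof:</u> Solve $dF=F\alpha$ on the universal cover, with $F=I$ at $z=0$. Integrating first in $\sigma$ and then in $\theta$ gives $\|F-I\|\le C\epsilon$ for $0\le\theta\le2\pi$.

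The monodromy $M=F(z+2\pi i)F(z)^{-1}\in I+\mathcal W_{\mathbb R}$ does not depend on $z$. Computing it on the middle circle, we find $\|M-I\|\le Ca(-L/2)$. Hence $X=\frac1{2\pi}\log M$ lies in $\mathcal W_{\mathbb R}$ and satisfies $L\|X\|\le C\epsilon$. Since $F(-1)=\Phi(1,t)^{-1}\Phi$ is single valued, $X$ vanishes at $\lambda=-1$.

It follows that $e^{izX}F$ is single valued and $C\epsilon$-close to $I$ on all of $Z_t(2)$. We factor it as $Pb^{-1}$ with $P\in I+\mathcal W_-$ and $b\in\mathcal W_+$. Then $P(1,t)=I$, and $G=e^{-izX}P=Fb$ satisfies
$$G^{-1}dG=b^{-1}\alpha b+b^{-1}db.$$
The $(0,1)$ part of the right side lies in $\mathcal W_+$. That of the left side is $P^{-1}\bar\partial P$, which lies in $\mathcal W_-$. So $P$ is holomorphic.

Applying $\pi_-$ to the $(1,0)$ part gives (2.3.1), with
$$\eta=-b(0)^{-1}A(\partial_z)\,b(0).$$
In particular $\eta$ is holomorphic and $|\eta|\le Ca(\sigma)$. Cauchy's estimates on $|x|=2$ and $|y|=2$ bound the $m$-th coefficients of $P-I$ and of $\eta$ by $C\epsilon2^{-|m|}$. Therefore $(P,X)$ is the solution of Theorem 2.3.

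The residue $\xi$ is the mean of $\eta$ over the middle circle, so $L|\xi|\le C\epsilon$. We put $\Phi_0=\Phi(1,t)$ and define $\hat\xi,\hat t$ by (2.4.2). Then $p$ is admissible and $\|p-p_*\|\le C\epsilon$. The identity $|x|^{-iX}P=(e^{-\theta X}F)\,b$ shows that $\Phi_p=\Phi$. $\square$

## 3 Finiteness near a bubble tree

**3.1** Let $N$ be closed and locally symmetric. By Nash's theorem we may embed it analytically and isometrically in some $\mathbb R^K$. Harmonic maps into $N$ then solve an equation $\Delta\phi=B(\phi)(d\phi,d\phi)$ with analytic $B$.

We recall how sequences of such maps degenerate. A *nodal model* consists of:

- a closed Riemann surface $\hat\Sigma$, possibly disconnected;
- $r\ge0$ pairs of disjoint coordinate discs in $\hat\Sigma$, with coordinates $x_a,y_a$;
- metrics $h_s$ which depend analytically on a small $s\in\mathbb R^d$, with $h_0$ conformal and $h_s=h_0$ on the discs.

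For small nonzero $t_1,\dots,t_r$, let $\Sigma_{s,t}$ be the Riemann surface obtained from $(\hat\Sigma,h_s)$ by replacing the $a$-th pair of unit discs by $Z_{t_a}$. We may shrink the discs by rescaling $x_a$, $y_a$ and $t_a$.

**Theorem:** *Let $\phi_k:\Sigma_k\to N$ be harmonic maps of bounded energy on closed Riemann surfaces of genus $g$. For a subsequence there are a nodal model and conformal identifications $\Sigma_k=\Sigma_{s_k,t_k}$, with $(s_k,t_k)\to0$, such that:*

*a) $\phi_k$ converges to a harmonic map $\phi_\infty:\hat\Sigma\to N$, smoothly on compact sets which avoid the centres of the discs.*

*b) For every $\epsilon>0$, after shrinking the discs, $|d\phi_k|\le\epsilon$ holds on all necks $Z_{t_{k,a}}(8)$ for large $k$.*

This is bubble tree convergence [SU], [Pa], [CT], [Zh], written in the plumbing coordinates of the Deligne–Mumford compactification [Wo, §2]. We recall how this form is reached.

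Mark points on $\Sigma_k$ to make it stable, and pass to a limit of marked curves. Use metrics which are cylindrical on the necks. If $\max|d\phi_k|$ is unbounded, mark two more points near a maximum, at distance $1/\max|d\phi_k|$ from each other. If it is bounded and b) fails, there are points with $|d\phi_k|\ge\epsilon$ in a neck whose distance from both ends tends to infinity; mark these. In either case the limit curve gains a component which carries a nonconstant harmonic sphere. The energies of such spheres have a positive lower bound, so the process ends.

**3.2** The Hopf differential $\langle\phi_z,\phi_z\rangle dz^2$ of a harmonic map is holomorphic. On a neck, therefore,
$$\kappa(\phi)=\int_0^{2\pi}\big(|\phi_\sigma|^2-|\phi_\theta|^2\big)\,d\theta$$
does not depend on $\sigma$. We say that the sequence in Theorem 3.1 has *short necks* if on each neck
$$\kappa(\phi_k)\,(\log|t_{k,a}|)^2\to0.\tag{3.2.1}$$
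The role of this quantity is known from [Zh]. We need the following standard estimate (compare [Pa]), which we prove in a form that also covers the CMC equation.

**Lemma:** *Let $u$ solve $\Delta u=B(u)(du,du)$ on $[\sigma_0,\sigma_1]\times S^1$, where the coefficients of the quadratic form $B$ and their first derivatives are bounded. Assume that $\kappa(u)$ does not depend on $\sigma$, and that $|du|\le\epsilon$ with $\epsilon$ small. Then at distance $\delta\ge1$ from the boundary*
$$|du|\le C\big(\epsilon e^{-\delta/2}+|\kappa(u)|^{1/2}\big).$$
*Both $C$ and the required smallness of $\epsilon$ depend only on $B$.*

<u>Proof:</u> Differentiating the equation shows that $v=u_\sigma$ and $v=u_\theta$ satisfy
$$|\Delta v|\le C\epsilon(|v|+|dv|).\tag{3.2.2}$$
Take $v=u_\theta$, which has mean zero on each circle, and put $\mu(\sigma)=\int|v|^2d\theta$. By Wirtinger's inequality and (3.2.2),
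$$\mu''=2\int\big(|dv|^2+\langle v,\Delta v\rangle\big)d\theta\ge\mu.$$
The maximum principle gives $\mu\le4\pi\epsilon^2e^{-\delta}$. Moreover $\int|du|^2d\theta=2\mu+\kappa(u)$. By (3.2.2) we have $\Delta|du|^2\ge-|du|^2$, and the mean value inequality yields the pointwise bound. $\square$

**3.3** For the rest of this section we fix a sequence as in Theorem 3.1 with short necks. Let $o_a$ be the value of $\phi_\infty$ at $x_a=0$.

By A.2, a neighbourhood $U_a$ of $o_a$ has an analytic embedding $\iota_a$ into some $GL(n,\mathbb R)$, with $\iota_a(o_a)=I$, such that $\phi$ is harmonic if and only if $\iota_a\circ\phi$ is. After shrinking $U_a$ we choose an open set $V_a\supset\iota_a(U_a)$ and an analytic map $\varrho_a:V_a\to U_a$ with $\varrho_a\circ\iota_a=\mathrm{id}$. Let $\mathcal U_a$ be an open neighbourhood of $p_*$ on which Propositions 2.4 and 2.5 hold with $V=V_a$.

Now we shrink the discs. By Lemma 3.2 and (3.2.1), on $Z_{t_{k,a}}(2)$ we have
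$$\int\max_\theta|d\phi_k|\,d\sigma\le C\epsilon+o(1),$$
and on the middle circle $|d\phi_k|\,\big|\log|t_{k,a}|\big|\to0$. Hence, for small discs and large $k$, the whole neck is mapped close to $o_a$. The quantities (2.6.1) for $\iota_a\circ\phi_k$ are then as small as we wish.

Theorem 2.6 gives admissible parameters $p_{k,a}$ for these maps, lying in a closed ball inside $\mathcal U_a$. The bound on the coefficients $\eta_m$ makes them relatively compact. We pass to a subsequence along which $p_{k,a}\to p_{\infty,a}\in\mathcal U_a$.

**3.4** Let $S$ be $\hat\Sigma$ with the open discs of radius $\frac12$ removed. Then $\Sigma_{s,t}$ is the union of $S$ and the necks, and these overlap in the collars. Fix $0<\gamma<1$ and consider the unknown
$$w=(\phi,s,p_1,\dots,p_r)\in\mathcal B=C^{2,\gamma}(S,\mathbb R^K)\times\mathbb R^d\times\mathcal P^r.$$
Our sequence defines points $w_k\in\mathcal B$, which converge to a point $w_\infty$.

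We extend $B$ and $\iota_a$ analytically to open subsets of $\mathbb R^K$, using the nearest point projection $\Pi$ onto $N$. Then $w_k$ and $w_\infty$ solve
$$\Delta_{h_s}\phi=B(\phi)(d\phi,d\phi)_{h_s}\quad\text{on }S,\tag{3.4.1}$$
$$\phi=\varrho_a\circ\Phi^\pm_{p_a}\quad\text{on the circles of radius }\tfrac12,\tag{3.4.2}$$
$$\mathcal R(p_a)=\iota_a\circ\phi\quad\text{on the circles of radius }1.\tag{3.4.3}$$

**Proposition:** *The solutions of (3.4.1)–(3.4.3) near $w_\infty$ lie in a finite dimensional analytic submanifold $\mathcal K$ of $\mathcal B$.*

<u>Proof:</u> The inclusion $C^{2,\gamma}(S^1)\subset\mathcal A$ is compact, since it factors through $H^2(S^1)$. By Proposition 2.5, the differences of the two sides of the equations define an analytic map $\mathcal E$ near $w_\infty$, with values in
$$C^{0,\gamma}(S,\mathbb R^K)\times C^{2,\gamma}(\partial S,\mathbb R^K)\times\mathcal A^{2r}.$$
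In its derivative at $w_\infty$ the following terms are compact:

- the lower order terms in (3.4.1);
- the right side of (3.4.2), which factors through $C^3$;
- the right side of (3.4.3);
- all derivatives with respect to finite dimensional variables.

What remains is the direct sum of $\dot\phi\mapsto(\Delta_{h_0}\dot\phi,\dot\phi|_{\partial S})$ and the operators $\partial_\eta\mathcal R(p_{\infty,a})$. These are Fredholm, by Schauder theory and Proposition 2.5. So $d\mathcal E(w_\infty)$ is Fredholm.

Compose $\mathcal E$ with a projection onto the range of $d\mathcal E(w_\infty)$. By the implicit function theorem, the zero set of the composition is the required manifold. $\square$

**3.5** Let $\mathcal F$ be any family of analytic functions, defined on a common neighbourhood of $w_\infty$ in $\mathcal B$, which vanish at the points $w_k$. It will express the geometric side conditions in section 4.

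Choose a small closed coordinate cube $Q\subset\mathcal K$ centred at $w_\infty$. Let $\mathcal M$ be the set of $w\in Q$ such that

1. $\Pi\circ\phi=\phi$ and (3.4.1) hold at every point of $S$;
2. $\iota_a\circ\phi=\Phi^\pm_{p_a}$ holds at every point of the collars;
3. every function in $\mathcal F$ vanishes at $w$;
4. every $p_a$ is admissible.

Then $w_k\in\mathcal M$ for large $k$.

Every $w\in\mathcal M$ defines a harmonic map on a closed surface. Indeed, $\iota_a\varrho_a\Phi_{p_a}-\Phi_{p_a}$ is analytic in the interior of the neck and vanishes on the collars, so it vanishes identically. Hence $\varrho_a\circ\Phi_{p_a}$ is a harmonic map into $N$. These maps fit together with $\phi$ to give a harmonic map
$$\phi_w:\Sigma_{s,t}\to N,$$
and $\phi_{w_k}=\phi_k$.

By a *deformation* we mean a smooth family of conformal structures $j_\tau$, $0\le\tau\le1$, on a closed surface, together with maps $\phi_\tau$ which are harmonic for $j_\tau$ and jointly of class $C^2$.

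A smooth path in $\mathcal M$ gives a deformation. Since $t_a\ne0$ along the path, the surfaces $\Sigma_{s,t}$ form a smooth bundle over $[0,1]$, which we trivialize. The maps are jointly $C^2$ on $S$, and they are jointly smooth on the open necks by (2.4.1).

We now use two finiteness theorems.

(i) The ring of germs of analytic functions along a compact cube is Noetherian [Fr]. So the common zeros in the cube of any family of such functions are the common zeros of finitely many of them.

(ii) Every set definable in the structure $\mathbb R_{\mathrm{an},\exp}$ is a finite union of connected analytic submanifolds [DM]. This applies to any subset of a compact cube given by finitely many equations and inequalities built from functions analytic near the cube, arithmetic operations, and the logarithm on $(0,\infty)$.

Conditions 1–3 and the equations $X_a|_{\lambda=-1}=0$ say that a family of functions, analytic near $Q$, vanishes. By (i), finitely many of them suffice. The remaining conditions are
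$$t_a\ne0,\qquad\hat\xi_a=\tfrac12\xi_a\log|t_a|^2,\qquad\hat t_a=\tfrac12t_a\log|t_a|^2.$$
By (ii), $\mathcal M$ is a finite union of connected analytic submanifolds. One of them contains infinitely many $w_k$, and any two of its points are joined by a smooth path in it. We have thus proved the following.

**Theorem:** *Let $\phi_k$ be a sequence as in Theorem 3.1 with short necks, and let $\mathcal F$ be as above. Then there is a subsequence any two members of which are joined by a deformation through maps $\phi_w$, where all functions in $\mathcal F$ vanish at $w$.*

## 4 Three applications

**4.1** A closed branched minimal surface in $N$ is a nonconstant weakly conformal harmonic map of a closed Riemann surface. Its area equals its energy. Two such surfaces belong to the same *deformation class* if a finite chain of deformations through branched minimal surfaces joins them. We use the analogous terminology in 4.2 and 4.3.

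**Theorem:** *Let $N$ be a closed locally symmetric Riemannian manifold. The closed branched minimal surfaces in $N$ of genus $g$ and area at most $\Lambda$ belong to finitely many deformation classes. Their areas form a finite set.*

<u>Proof:</u> The derivative of the energy along a deformation has two terms. One contains the tension field, and the other contains the Hopf differential. Both vanish for minimal surfaces, so the area is constant on each class.

Suppose there were a sequence $\phi_k$ of surfaces of genus $g$ and area at most $\Lambda$ in pairwise different classes. Apply Theorem 3.1. The maps are weakly conformal, so $\kappa=0$ and the necks are short.

Let $\mathcal F$ consist of the components, at all points of $S$, of the $h_s$-tracefree part of $\langle d\phi,d\phi\rangle$. If these vanish at $w$, the Hopf differential of $\phi_w$ vanishes on $S$ and hence everywhere. By Theorem 3.5 two members of the sequence lie in the same class, a contradiction. $\square$

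**Remark:** The genus has to be bounded. The areas of Lawson's surfaces $\xi_{1,g}\subset S^3$ tend to $8\pi$ from below [HHT]. Finiteness of the set of areas extends to nonorientable surfaces by passing to the orientation cover.

The theorem has a consequence for the eigenvalues $\lambda_k(h)$ of the Laplacian. We understand critical metrics in the sense of [EI].

**Corollary:** *On a given closed surface and for given $k\ge1$, the functional $\lambda_k(h)\,\mathrm{Area}(h)$ has only finitely many critical values.*

<u>Proof:</u> A critical metric, scaled so that $\lambda_k=2$, is induced by a minimal immersion into a unit sphere whose components are $\lambda_k$-eigenfunctions [EI]. The multiplicity of $\lambda_k$ is bounded in terms of $k$ and the genus [Ch], so one sphere serves for all critical metrics. The functional is bounded in the same terms [Ko], and it equals twice the area of the immersion. $\square$

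**4.2** Now we fix the conformal structure and drop conformality.

**Theorem:** *Let $\Sigma$ be a closed Riemann surface and $N$ a closed locally symmetric Riemannian manifold. The harmonic maps $\Sigma\to N$ of energy at most $\Lambda$ belong to finitely many classes under deformation with fixed conformal structure. Their energies form a finite set.*

<u>Proof:</u> The energy is constant on each class, by the first variation formula. Suppose that maps $\phi_k$ of energy at most $\Lambda$ lie in pairwise different classes.

Give $\Sigma$ a conformal metric of constant curvature. Then $N\times\Sigma$ is locally symmetric, and the graphs $(\phi_k,\mathrm{id})$ are harmonic maps of bounded energy. We apply Theorem 3.1 to them. Their second components become biholomorphic maps $\psi_k:\Sigma_{s_k,t_k}\to\Sigma$.

The Hopf differentials of the $\phi_k$ are bounded in $L^1(\Sigma)$ and lie in a finite dimensional space. Hence they are uniformly bounded on $\Sigma$. The Hopf differential of the graph is their pullback by $\psi_k$. Since $\kappa(\psi_k)=0$, Lemma 3.2 gives $|d\psi_k|\le C|t_{k,a}|^{1/4}$ on the middle circle of each neck. So the graphs satisfy $|\kappa|\le C|t_{k,a}|^{1/2}$, and the necks are short.

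Let $\mathcal F$ express, as in 4.1, that the second component is weakly conformal. Theorem 3.5 joins two of the graphs by a deformation $(\phi_\tau,\psi_\tau)$ in which each $\psi_\tau$ is harmonic and weakly conformal. Thus $\psi_\tau$ is holomorphic or antiholomorphic. Its degree is $1$ by continuity, so it is biholomorphic.

The maps $\phi_\tau\circ\psi_\tau^{-1}:\Sigma\to N$ are harmonic and join two members of the sequence. This is a contradiction. $\square$

**Remark:** For a sequence of such maps which converges to a bubble tree, the energy identity of [Pa] therefore holds without passing to the limit. For all large $k$, $E(\phi_k)$ equals the energy of the weak limit plus the energies of the bubbles.

**4.3** Finally we return to the surfaces studied in [DH]. A closed branched surface of mean curvature $1$ is a nonconstant weakly conformal map $f$ of a closed Riemann surface into $\mathbb R^3$ which, in conformal coordinates, satisfies
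$$\Delta f=2f_\sigma\times f_\theta.\tag{4.3.1}$$
We deform such surfaces by deforming their Gauss maps, and we ignore translations.

**Theorem:** *The closed branched surfaces in $\mathbb R^3$ of mean curvature $1$, genus $g$ and area at most $\Lambda$ belong to finitely many deformation classes. Their areas form a finite set.*

<u>Proof:</u> A weakly conformal solution of (4.3.1) is a critical point of
$$J=E(f)+\tfrac23\int\langle f,f_\sigma\times f_\theta\rangle\,d\sigma\,d\theta,$$
with respect to both $f$ and the conformal structure. Multiplying (4.3.1) by $f$ and integrating gives $J=E(f)/3$. So the area is constant along deformations.

Suppose that surfaces $f_k$ as in the statement lie in pairwise different classes. By A.3, their Gauss maps $\nu_k$ are harmonic maps into $S^2$ of energy at most $2\Lambda+4\pi(g-1)$. We apply Theorem 3.1 to them.

By (A.3.2), $|df_k|$ is small on the necks. Lemma 3.2, applied to (4.3.1), gives $|df_k|\le C|t_{k,a}|^{1/4}$ on the middle circles. Using (A.3.2) again we get $|\kappa(\nu_k)|\le C|t_{k,a}|^{1/4}$. So the necks are short.

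By A.3, a harmonic map $\nu$ gives a closed surface if the closed form $\beta=\nu\times(d\nu\circ j)$ is exact. We must express this by analytic functions of $w$.

The integral of $\beta$ along a fixed path in $S$ is analytic in $w$. We first put the periods over the circles $|x_a|=1$ into $\mathcal F$. Suppose that these vanish. Then, by (A.3.3), the integral of $\beta$ through the $a$-th neck from $x_a=1$ to $y_a=1$ is a fixed linear function of
$$\frac{d}{d\vartheta}\Big|_{\vartheta=0}\mathrm{Iw}\big(e^{-iY_a}P_a(t_a,1)\big)(e^{i\vartheta}).$$
This expression is analytic in $p_a$.

The first homology of $\Sigma_{s,t}$ is generated by finitely many cycles, each made of fixed paths in $S$ and of such crossings. We add the resulting analytic expressions for their periods to $\mathcal F$. All functions in $\mathcal F$ vanish at the points $w_k$.

Theorem 3.5 now joins two of the $\nu_k$ through harmonic maps for which $\beta$ is exact. Integrating (A.3.1) gives a family of weakly conformal solutions of (4.3.1) between the two surfaces. Their area is constant, so none of them is a constant map. This is a contradiction. $\square$

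## A Appendix

Here we collect the standard formulas used above.

**A.1** For the form (2.1.3) one computes
$$d\alpha+\alpha\wedge\alpha=(1-\lambda^{-1})(dA'+A\wedge A)+(1-\lambda)(dA''+A\wedge A).$$
The Maurer–Cartan equation for $\Phi$ is $dA+2A\wedge A=0$, and $A$ is coclosed if and only if $dA'=dA''$. So $\alpha$ is flat exactly when $\Phi$ is harmonic [Uh]. A solution of $dF=F\alpha$ which equals $I$ at a point $z_0$ takes values in $I+\mathcal W_{\mathbb R}$. Its value at $\lambda=-1$ is $\Phi(z_0)^{-1}\Phi$.

**A.2** Near any of its points, $N$ is isometric to a neighbourhood of a point $(0,o)$ in $\mathbb R^m\times N'$, where $N'$ is a symmetric space with semisimple isometry group. Let $s_q$ be the geodesic symmetry of $N'$ at $q$, and define the Cartan map
$$\iota(v,q)=\mathrm{diag}\big(e^{v_1},\dots,e^{v_m},\mathrm{Ad}(s_os_q)\big).$$
If $T$ is an infinitesimal transvection at $q$, then $s_{\exp(\tau T)q}=s_q\exp(-2\tau T)$. Hence $\iota$ maps geodesics to translates of one parameter subgroups. It is an immersion, because $\mathrm{ad}$ is injective.

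Thus $\iota$ is locally an analytic embedding, and it is affine for the canonical torsion free connection on $GL(n,\mathbb R)$. It carries the tension field of $\phi$ to that of $\Phi=\iota\circ\phi$, which in conformal coordinates is a multiple of
$$\Delta\Phi-\Phi_\sigma\Phi^{-1}\Phi_\sigma-\Phi_\theta\Phi^{-1}\Phi_\theta.$$
This vanishes if and only if $\Phi^{-1}d\Phi$ is coclosed.

**A.3** Let $f$ be as in 4.3. Equation (4.3.1) has the form $\partial_{\bar z}f_z=\Omega f_z$ with a smooth matrix $\Omega$. Near a branch point, $f_z$ is therefore a power of $z$ times a smooth nonvanishing vector. So the Gauss map $\nu$, the unit vector in the direction of $f_\sigma\times f_\theta$, is smooth everywhere. It is harmonic by the Ruh–Vilms theorem.

Branch points increase the total curvature in the Gauss–Bonnet formula. Hence
$$E(\nu)=2\,\mathrm{Area}(f)-\int K\,dA\le2\,\mathrm{Area}(f)+4\pi(g-1).$$

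Since the mean curvature is $1$, the complex linear part of $d\nu$ is $-df$. With $j$ the complex structure of the domain, this reads
$$2\,df=\nu\times(d\nu\circ j)-d\nu.\tag{A.3.1}$$
Splitting $d\nu$ into its linear and antilinear parts gives
$$|df|\le|d\nu|,\qquad\big||\nu_\sigma|^2-|\nu_\theta|^2\big|\le C|df|\,|d\nu|.\tag{A.3.2}$$

Conversely, for any harmonic $\nu$ the right side of (A.3.1) is closed. A primitive $f$ satisfies $f_\theta=\nu\times f_\sigma$ and
$$\Delta f=\tfrac12|d\nu|^2\nu+\nu_\sigma\times\nu_\theta=2f_\sigma\times f_\theta.$$
So it is a weakly conformal solution of (4.3.1).

For $S^2$ the Cartan map is $\iota(\nu)=(I-2oo^\top)(I-2\nu\nu^\top)$, and $A=\nu\,d\nu^\top-d\nu\,\nu^\top$. Up to sign, the components of $\nu\times(d\nu\circ j)$ are the off-diagonal entries of $A\circ j=i(A'-A'')$.

Let a dot denote $d/d\vartheta$ at $\lambda=e^{i\vartheta}=1$. Differentiating $dF=F\alpha$ gives the Sym formula $d\dot F=A\circ j$. For the frame (2.4.3) this becomes
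$$A\circ j=\dot X\,d\theta+d\dot F_0,\qquad F_0=\mathrm{Iw}\big(|x|^{-iX}P\big).\tag{A.3.3}$$
Here $F_0$ is single valued and equals $I$ at $x=1$. The period around the neck is $2\pi\dot X$. If it vanishes, the integral from $x=1$ to $y=1$ is the value of $\dot F_0$ at $y=1$.
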